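\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\BN}{\mathrm{BN}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ra}{\rightarrow}
\newcommand{\wtl}{\widetilde}

\title{Long differentials in the Lee spectral sequence:\\
Khovanov homology as persistent homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Lee spectral sequence of a knot can have a non-zero
differential of any given length, answering a question of Manolescu and
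Marengon, and that the greatest length among knots with at most $c$ crossings
has order $\sqrt c$. The same knots have arbitrarily long differentials in
Rasmussen's spectral sequence from HOMFLY-PT to $\mathfrak{sl}_1$ homology.
\end{abstract}

\section*{Introduction}

Khovanov homology \cite{Kh00} is computed from a Boolean lattice whose elements
are labelled by modules: a \emph{coloured poset} in the sense of Everitt and
Turner \cite{ET09}. By deforming the colouring, Lee \cite{Lee} obtained a
spectral sequence from the rational Khovanov homology of a knot to $\Q^2$, whose
$r$-th differential $d_r$ has bidegree $(1,4r)$. It underlies Rasmussen's
invariant \cite{Ras10}, and has an analogue in characteristic two due to
Bar-Natan and Turner \cite{BN05,Tur}. For a long time $d_1$ was the only
differential to have been seen in Lee's sequence, in line with the knight move
conjecture \cite{BN02}. The higher ones do vanish for alternating knots
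\cite{Lee} and for knots of unknotting number at most two \cite{AD}. Manolescu
and Marengon \cite{MM} then found a knot for which a computer calculation shows
$d_2\neq0$, and asked whether $d_r$ can be non-zero for each $r\geq3$.

The lengths of the differentials record the orders of torsion in Bar-Natan
homology, a module over a polynomial ring in one variable $H$. The largest such
order over a field $k$, written $\ord_k(K)$, gives lower bounds for unknotting
number \cite{Al,AD}, ribbon distance \cite{Sar} and proper rational unknotting
number \cite{ILM}. Its counterpart in knot Floer homology is unbounded on torus
knots \cite{JMZ}. A related integral invariant $\lambda$ is also known to be
unbounded \cite{ILM}, but by means of connected sums, and these never raise
$\ord_k$. The question behind this paper is: how long can the differentials be?

They can have any length. To see this we replace the Boolean lattice by a
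product of copies of the Bruhat order on the symmetric group $S_3$. For a certain
class of knots this identifies the top Bar-Natan homology group with the
persistent homology of a function on the vertices of a cube. The order of a
torsion class becomes the height of the barrier between two local minima, and
high barriers can be built by hand. No computer calculation is involved.

Section 1 recalls Bar-Natan homology. In Section 2 we introduce \emph{switch
diagrams} and their persistence modules. The main technical result, Theorem
\ref{thm:knot} in Section 3, realises each of these modules as a homology group
of a knot. Section 4 constructs a switch diagram with a high barrier. In Section
5 we prove an upper bound for the torsion order of an arbitrary knot, which
shows that the examples are optimal up to a constant factor, and Section 6
carries the argument over to HOMFLY-PT homology. The outcome is

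\begin{maintheorem}
\begin{enumerate}
\item For every $r\geq1$ there is a knot whose reduced Bar-Natan homology has
$\Z[H]/(H^r)$ as a direct summand. For every $r\geq1$ there is a knot whose Lee
spectral sequence has $d_r\neq0$ over every field of characteristic other than
two.
\item For every field $k$, the maximum of $\ord_k(K)$ over the knots with at most
$c$ crossings satisfies
$$
\bigl\lfloor\sqrt c/107\bigr\rfloor\ \leq\ \max_K\,\ord_k(K)\ \leq\ 62\sqrt c.
$$
\item Rasmussen's spectral sequence from the reduced HOMFLY-PT homology of a knot
to its $\mathfrak{sl}_1$ homology can have arbitrarily long non-zero
differentials.
\end{enumerate}
\end{maintheorem}

\section{The Bar-Natan colouring and its torsion}\label{sec:BN}

We follow \cite{BN05,Kh06}, and grade complexes cohomologically. Let $R=\Z[H]$
and let $V=R[x]/(x^2-Hx)$ be the Frobenius algebra with
$$
\Delta(1)=1\otimes x+x\otimes1-H\,1\otimes1,\qquad\Delta(x)=x\otimes x,\qquad
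\varepsilon(1)=0,\qquad\varepsilon(x)=1.
$$
If $D$ is a link diagram, colour the Boolean lattice on its crossings by giving
each complete resolution one tensor factor $V$ for each circle. The resulting
cube complex, with the usual grading shifts, is $C(D)$.

A point $P$ of $D$ away from the crossings gives a chain map $x_P$, the
\emph{dot} at $P$, which multiplies by $x$ on the circle through $P$. The reduced
complex is $\wtl C(D)=C(D)/x_PC(D)$. For a knot $K$ its homology $\BN^*(K)$ is an
invariant, the \emph{reduced Bar-Natan homology}. We write $\BN^*(K;k)$ when the
coefficients are in a field $k$.

A finitely generated complex $C$ of free graded $k[H]$-modules is homotopy
equivalent to a direct sum of shifted copies of $k[H]$ and of the complexes
$$
P_r=\bigl(k[H]\xrightarrow{\ H^r\ }k[H]\bigr),\qquad r\geq1.
$$
Let $\ord(C)$ be the least $r\geq0$ such that $H^r$ kills the torsion submodule
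of the homology of $C$, and put $\ord_k(K)=\ord(\wtl C(D)\otimes k)$. The
K\"unneth formula gives
\begin{equation}\label{eq:kunneth}
\ord(C\otimes C')\leq\max\{\ord(C),\ord(C')\}.
\end{equation}
Setting $H=1$ turns $C$ into a filtered complex, whose spectral sequence has a
non-zero $r$-th differential exactly when $P_r$ occurs in $C$. For
$\wtl C(D)\otimes\mathbb F_2$ this is the reduced Bar-Natan--Turner spectral
sequence. The relation to Lee's sequence is also well known.

\begin{lemma}\label{lem:lee}
Let $k$ have characteristic other than two. If $k[H]/(H^{2r})$ is a summand of
$\BN^*(K;k)$, then $d_r\neq0$ in the Lee spectral sequence of $K$ over $k$. If
$d_r\neq0$, then $\ord_k(K)\geq2r-1$.
\end{lemma}

\begin{proof}
Lee's sequence comes from the cube complex $C_{\rm Lee}$ of the Frobenius algebra
$k[t][X]/(X^2-t)$ over $k[t]$, and $d_r\neq0$ exactly when its homology has a
summand $k[t]/(t^r)$. The substitution $X=x-H/2$, $t=H^2/4$ identifies
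$C(D)\otimes k$ with $C_{\rm Lee}\otimes_{k[t]}k[H]$. Hence $\wtl C(D)\otimes k$
is $C_{\rm Lee}$ with $H$ acting as $-2X_P$. It remains to note that, as a
$k[t]$-module, $k[H]/(H^j)$ is
$k[t]/(t^{\lceil j/2\rceil})\oplus k[t]/(t^{\lfloor j/2\rfloor})$.
\end{proof}

\section{Switch diagrams and their persistence modules}\label{sec:switch}

Consider a rectangle with three marked points on the top and three on the bottom.
In Temperley--Lieb notation the five crossingless matchings of these points are
$$
1,\ e_1e_2,\ e_2e_1\qquad\text{and}\qquad e_1,\ e_2.
$$
The first three each consist of three parallel arcs, and are rotations of one
another. We call them \emph{parallel}. In the last two every arc joins
consecutive points of the boundary, and we call them \emph{triangular}. A
parallel and a triangular matching always differ by one saddle. Gluing two
matchings $y,z$ along their boundary gives
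\begin{equation}\label{eq:count}
\begin{cases}
3\text{ circles}&\text{if }y=z,\\
2\text{ circles}&\text{if one is parallel and the other triangular},\\
1\text{ circle}&\text{otherwise.}
\end{cases}
\end{equation}

\begin{definition}
A \emph{switch diagram} $S$ consists of
\begin{itemize}
\item finitely many disjoint discs in the sphere, the \emph{switches}, each
identified with the rectangle above by an orientation preserving map, and
\item a non-empty compact $1$-manifold, embedded outside the switches, whose
boundary is the set of marked points. Its components are the \emph{arcs} of $S$.
\end{itemize}
A \emph{state} $s$ fills each switch with $e_1e_2$ or $e_2e_1$. If $f(s)$ is the
number of circles that result, the \emph{energy} of $s$ is
$E(s)=\frac12(\max f-f(s))$.
\end{definition}

Two states are \emph{adjacent} if they differ at one switch, so that the states
are the vertices of a cube graph. By (\ref{eq:count}) the values of $f$ at
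adjacent states differ by $0$ or $2$. Thus $E$ is integer valued and changes by
at most one along an edge. Let $X_n$ be the subgraph induced on the states with
$E\leq n$.

\begin{definition}
The \emph{persistence module} $\Pi(S)$ is the $R$-module with a generator $[s]$
for each state, and relations
$$
[s']=H^{E(s')-E(s)}[s]\qquad\text{for adjacent $s,s'$ with }E(s')\geq E(s).
$$
The \emph{barrier} $\ell(S)$ is the least $\ell\geq0$ such that, for every $n$,
any two states of $X_n$ are joined by a path in $X_{n+\ell}$.
\end{definition}

This module is the degree zero persistent homology of the filtration $X_n$, in
the form given in \cite{ZC}. The next lemma is its usual decomposition into
bars, which in degree zero is valid over $\Z$.

\begin{lemma}\label{lem:bars}
We have $\Pi(S)\cong R\oplus\bigoplus_iR/(H^{\ell_i})$, and the largest of the
$\ell_i$ is $\ell(S)$, the maximum of the empty set being $0$.
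\end{lemma}

\begin{proof}
Give $[s]$ degree $E(s)$ and $H$ degree $1$. The degree $n$ part of $\Pi(S)$ is
then the free abelian group on the components of $X_n$, and $H$ acts through the
inclusion $X_n\subset X_{n+1}$.

List the states in order of non-decreasing energy, starting with $s_0$. For
$s\neq s_0$, let $n(s)$ be least such that $s$ is joined in $X_{n(s)}$ to an
earlier state $s^-$. The element $z_s=[s]-H^{E(s)-E(s^-)}[s^-]$ is killed by
$H^{n(s)-E(s)}$, and the $z_s$ together with $[s_0]$ generate $\Pi(S)$. This
gives a graded surjection
$$
R\oplus\bigoplus_{s\neq s_0}R/(H^{n(s)-E(s)})\longrightarrow\Pi(S).
$$
In degree $n$ the left side is free abelian on the states that come first in
their component of $X_n$. The ranks agree, so the map is an isomorphism.

Finally, $X_n$ is connected for large $n$. Hence the torsion in degree $n$ is
spanned by the differences of components of $X_n$, and $H^{\ell(S)}$ is the least
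power of $H$ that kills all the torsion.
\end{proof}

We will use two constructions with switch diagrams.

\subsubsection*{Freezing.}
To \emph{freeze} a switch is to fill it permanently with $e_1e_2$. This gives a
switch diagram with one switch fewer.

\begin{lemma}\label{lem:freeze}
If $0\leq r\leq\ell(S)$, then a diagram with barrier exactly $r$ can be obtained
from $S$ by freezing switches.
\end{lemma}

\begin{proof}
Let $S'$ result from freezing one switch. Its states form a face of the cube of
$S$, and its energy is the restriction of $E$ up to a constant. Any two states of
$X_n$ are equal or adjacent to states of this face lying in $X_{n+1}$, and these
are joined in $X_{n+1+\ell(S')}$. So $\ell(S')\geq\ell(S)-1$. When all the
switches are frozen the barrier is $0$, and the value $r$ is therefore taken
along the way.
\end{proof}

\subsubsection*{Adding a clasp.}
A \emph{clasp} is a switch whose top right and bottom right points are joined by
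a small loop, so that it has four free ends. Either of the fillings $e_1e_2$ and
$e_2e_1$ turns a clasp into the tangle with one arc joining the top two ends and
another joining the bottom two.

Given two segments of arcs of $S$ that face each other across a complementary
region, we may thus replace them by a clasp without changing the circles of any
state. The cube acquires a new coordinate on which $E$ does not depend, so
$\Pi(S)$ is unchanged.

\section{The coloured poset of a switch diagram}\label{sec:poset}

In this section we realise $\Pi(S)$ in the homology of a knot. Let $\sigma_i$ be
the braid generator with $0$-resolution $1$ and $1$-resolution $e_i$. Filling
every switch of $S$ with $\sigma_1\sigma_2\sigma_1$ gives a link diagram $D(S)$,
a perturbed triple crossing diagram in the sense of Adams \cite{Ad}.

Such a diagram has a natural orientation (cf.\ \cite{AHP}). Shade the regions of
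$S$ like a chessboard and orient the arcs as the boundary of the shaded part. The
six ends at a switch then point alternately in and out. The three strands of
$\sigma_1\sigma_2\sigma_1$ join opposite ends, so the orientation extends over
them. In each switch the middle crossing is positive and the other two are
negative.

\begin{theorem}\label{thm:knot}
Every switch diagram $S$ can be enlarged, by adding clasps, to a diagram $S'$
such that $D(S')$ represents a knot $K$ with
$$
\BN^0(K)\cong\Pi(S)\qquad\text{and}\qquad\BN^i(K)=0\ \text{ for }i>0.
$$
If $S$ is connected and has $\nu\geq1$ switches, then $D(S')$ can be chosen with
at most $57\nu$ crossings.
\end{theorem}

Before proving this we shrink the cube. The following is the simplification by
which Bar-Natan proves invariance under the third Reidemeister move \cite{BN07}.

\begin{lemma}\label{lem:local}
In the category of dotted cobordisms associated with $V$, the unshifted complex
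of $\sigma_1\sigma_2\sigma_1$ is homotopy equivalent to a complex
$$
1\longrightarrow e_1\oplus e_2\longrightarrow e_1e_2\oplus e_2e_1
$$
in degrees $0,1,2$. On each $e_i$ the second map is the saddle to $e_1e_2$ minus
the saddle to $e_2e_1$.
\end{lemma}

\begin{proof}
The vertices $100$, $001$ and $111$ of the cube carry $e_1$. The vertex $101$
carries $e_1$ together with a circle, and splits into two copies of $e_1$
according to the label $1$ or $x$ on the circle. The first copy maps to $111$ by
$\pm\mathrm{id}$. Each of $100$ and $001$ maps to the second copy by
$\pm\mathrm{id}$. Cancel the first copy against $111$ and the second against
$001$ by Gaussian elimination. Five objects remain, and the only new component of
the differential goes from $100$ to $011$ and is a saddle up to sign.

All six components are now saddles up to sign. The two composites of saddles from
$1$ to $e_1e_2$ are the same non-zero cobordism, and likewise for $e_2e_1$. So
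$d^2=0$ forces the ratio of the two signs leaving $e_i$ to be independent of $i$.
Changing the signs of summands gives the stated form.
\end{proof}

The five objects are indexed by the elements of $S_3$ other than the longest, and
the saddles by the covering relations of the Bruhat order. So $S$ determines a
colouring of a product of Bruhat orders, one for each switch: an element $t$ is
coloured by the module $V(t)$ with a factor $V$ for each circle of the
corresponding filling, or by zero if some coordinate is the longest element.
Applying Lemma \ref{lem:local} at every switch replaces $C(D(S))$ by the analogue
of the cube complex for this coloured poset (cf.\ \cite{ET09,ET15}).

We need only its last differential. With $\nu$ switches there are $2\nu$ negative
crossings, so the complex ends in degree $0$. Its homology there is
\begin{equation}\label{eq:M}
M(S)=\Bigl(\bigoplus_{\text{states }s}V(s)\Bigr)\Big/
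\bigl\langle\,\alpha(y)-\alpha'(y)\,\bigr\rangle.
\end{equation}
Here $y$ runs through $V(t)$, where $t$ is obtained from a state by putting a
triangular matching in one switch, and $\alpha,\alpha'$ are the saddle maps from
$V(t)$ to the two states that agree with $t$ elsewhere. The dots on the arcs of
$S$ act on $M(S)$.

\begin{proposition}\label{prop:dots}
The quotient of $M(S)$ by the images of all the dots is isomorphic to $\Pi(S)$.
\end{proposition}

\begin{proof}
Modulo dots, each of $V(s)$ and $V(t)$ is a copy of $R$ generated by
$1\otimes\cdots\otimes1$. A saddle that merges circles acts as $1$, and one that
splits a circle acts as $-H$. Write $1_s$ for the generator at the state $s$.

Fix adjacent states $s,s'$, containing $e_1e_2$ and $e_2e_1$ respectively in the
switch where they differ. Outside this switch they give a matching $z$ of its six
points, and some circles that play no role. We read off the relations from
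(\ref{eq:count}).
\begin{itemize}
\item If $z=e_1e_2$, then $E(s')=E(s)+1$. Either triangular filling splits into
$s$ and merges into $s'$, giving $1_{s'}=-H\,1_s$. The case $z=e_2e_1$ is
symmetric.
\item If $z=1$, then $E(s')=E(s)$. All four saddles merge, giving $1_{s'}=1_s$.
\item If $z$ is triangular, then $E(s')=E(s)$. The filling $z$ gives
$1_{s'}=1_s$, and the other triangular filling gives $-H$ times this relation.
\end{itemize}
Thus $1_s\mapsto(-1)^{E(s)}[s]$ is an isomorphism.
\end{proof}

\begin{lemma}\label{lem:clasp}
The dots at the four ends of a clasp all act in the same way on $M(S)$.
\end{lemma}

\begin{proof}
The top two ends lie on the same circle in every state, and so do the bottom two.
Let $P$ be a bottom end and $Q$ a top end. Let $s,s'$ contain $e_1e_2$ and
$e_2e_1$ in the clasp and agree elsewhere. Then $V(s)$ and $V(s')$ are
canonically identified, and we write $y\mapsto y'$ for the identification.

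Filling the clasp with $e_1$ gives the same circles together with one more, which
runs through the small loop. The saddle to $s$ merges the extra circle with the
bottom arc, and the saddle to $s'$ merges it with the top arc. Labelling it by $1$
gives the relation $y=y'$ in (\ref{eq:M}), and labelling it by $x$ gives
$x_Py=x_Qy'$. So $x_P-x_Q$ kills the images of $V(s)$ and $V(s')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:knot}]
By first adding clasps, and counting them as ordinary switches, we may assume
that $S$ is connected and has $\nu\geq1$ switches. Around each switch add five
clasps, one between each of five pairs of consecutive ends. The link that results
has at most $3\nu+2\cdot5\nu=13\nu$ components.

If it has more than one, then two components meet in a switch or a clasp, and so
two different components have consecutive ends there. Add a clasp between these
ends. A clasp filled with $\sigma_1\sigma_2\sigma_1$ is isotopic to the two-strand
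braid $\sigma_1^2$, which joins top ends to bottom ends. Hence the two components
become one. Continuing in this way we reach a knot diagram $D(S')$ with at most
$19\nu$ switches, and so at most $57\nu$ crossings.

Take the base point $P$ on an arc of $S$. The simplified complex ends in degree
$0$, so $\BN^i(K)=0$ for $i>0$ and $\BN^0(K)=M(S')/x_PM(S')$. By Lemma
\ref{lem:clasp} and the connectedness of $S$, every dot not on the small loop of
an added clasp acts as $x_P$. Every circle of every state carries such a dot.
Proposition \ref{prop:dots} now gives $\BN^0(K)\cong\Pi(S')\cong\Pi(S)$.
\end{proof}

\section{A switch diagram with a high barrier}\label{sec:barrier}

It remains to find switch diagrams with $\ell(S)$ large. We begin with a class of
examples in which the circles are easy to count.

\begin{example}[Directed graphs]\label{ex:digraph}
Let $G$ be a directed graph embedded in the sphere. Suppose that every vertex has
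exactly two outgoing edges, and that they are consecutive in the cyclic order at
the vertex. Thicken $G$ to a planar surface. Near each vertex choose a disc that
meets the surface in a letter Y, whose arms lead along the two outgoing edges and
whose stem leads to the rest of the vertex.

In this disc the boundary of the surface is a triangular matching. Cutting one
arm or the other gives two different parallel matchings, and we identify the disc
with the rectangle so that these are $e_1e_2$ and $e_2e_1$. The discs, with the
boundary of the surface outside them, form a switch diagram $S_G$.

A state $s$ amounts to a choice of one outgoing edge at each vertex. Its circles
bound a regular neighbourhood of the spanning subgraph $G_s$ formed by the chosen
edges. Each component of $G_s$ contains exactly one cycle, which is directed, so
its neighbourhood is an annulus. Hence $f(s)$ is twice the number of directed
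cycles in $G_s$.
\end{example}

We choose $G$ so as to imitate the hard-core lattice gas on a square grid, whose
two densest configurations are known to be separated by a barrier proportional to
the side of the grid (see \cite{NZB}).

\begin{proposition}\label{prop:barrier}
For every $m\geq1$ there is a connected switch diagram with at most $200m^2$
switches and with barrier at least $m$.
\end{proposition}

\begin{proof}
Put $L=8m+2$. Let $\Gamma$ be the product of a cycle with $L$ vertices and a path
with $L$ vertices, drawn on the sphere as a cylindrical grid. It has $L$
\emph{rings}, the copies of the cycle, and $L$ \emph{meridians}, the copies of the
path. As $L$ is even we may colour the vertices alternately black and white.

The vertices of $G$ are the midpoints of the edges of $\Gamma$. Around each vertex
$v$ of $\Gamma$ draw a directed cycle $Z_v$ through the midpoints of the edges at
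$v$, clockwise if $v$ is black and anticlockwise if $v$ is white. Let $G$ be the
union of the $Z_v$. Two of these cycles touch at each midpoint, and both cross the
edge of $\Gamma$ with its black end on their right. In particular the two outgoing
edges are consecutive, and Example \ref{ex:digraph} applies. The diagram $S_G$ is
connected and has $2L^2-L\leq200m^2$ switches.

A state assigns each edge of $\Gamma$ to one of its ends $v$, its \emph{owner}, by
choosing the outgoing edge that lies on $Z_v$. Call $v$ \emph{full} if it owns all
its edges, that is, if $Z_v\subset G_s$.

\subsubsection*{Weights of cycles.}
Give weight $3/8$ to the edges of the two outermost rings, and weight $1/4$ to all
other edges of $\Gamma$. The weights at each vertex sum to $1$, and the total
weight is $L^2/2$. The weight of a directed cycle $Z$ of $G$ is the sum of the
weights of the edges that it crosses, so each $Z_v$ has weight $1$. We claim that
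every other directed cycle has weight at least $2$.

Regard the weights as a flow along $\Gamma$ with a unit source at each black
vertex and a unit sink at each white one. The simple closed curve $Z$ always has
the black end on its right, so its weight is the flux through it, a positive
integer. If this integer is $1$, then $Z$ crosses at most four edges and traces a
cycle of length at most four in the dual graph of $\Gamma$. The dual graph is a
cylindrical grid of circumference $L\geq10$ with two poles added. Its cycles of
length at most four surround either a single vertex of $\Gamma$ or two adjacent
vertices of an outermost ring. In the second case the crossed edges have ends of
both colours on the same side of $Z$, which is impossible. In the first case
consecutive crossed edges share only the surrounded vertex $v$, so $Z=Z_v$. This
proves the claim.

\subsubsection*{A lower bound for the energy.}
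For a state $s$, let $W(s)$ be the total weight of the edges whose owner is not
full. The number of full vertices is $L^2/2-W(s)$. The cycles of $G_s$ are
disjoint, so by the claim there are at most $W(s)/2$ of them besides the $Z_v$.
Thus $G_s$ has at most $L^2/2-W(s)/2$ cycles.

Let $s_\bullet$ be the state in which every edge has a black owner, and $s_\circ$
the state in which every edge has a white owner. Both have $L^2/2$ cycles.
Therefore
$$
E(s_\bullet)=E(s_\circ)=0,\qquad E(s)\geq W(s)/2\ \text{ for all }s.
$$

\subsubsection*{Paths from $s_\bullet$ to $s_\circ$.}
Follow any such path, and let $U$ be the set of vertices of $\Gamma$ that meet an
edge with a white owner. This set starts empty, ends as the whole vertex set, and
changes by at most two vertices at each step. Let $s$ be the first state at which
$U$ contains a whole ring or a whole meridian.

The $L$ lines of the other family are disjoint and all meet $U$. None of them was
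contained in $U$ at the previous step, so at least $L-2$ of them are still not
contained in $U$. Each of these has an edge from a vertex $u\in U$ to a vertex
outside $U$, and this edge has a black owner. So $u$ meets edges with owners of
both colours. It follows that $u$ owns an edge but is not full.

Hence $W(s)\geq(L-2)/4$ and $E(s)\geq(L-2)/8=m$. The states $s_\bullet$ and
$s_\circ$ of $X_0$ are therefore not joined in $X_{m-1}$, and $\ell(S_G)\geq m$.
\end{proof}

\section{Cutting a diagram along a curve}\label{sec:cut}

We now turn to the upper bound. Fix a field $k$, and in this section let $C(D)$
stand for either the reduced or the unreduced complex over $k[H]$.

\begin{theorem}\label{thm:upper}
If $D$ is a link diagram with $c$ crossings, then $\ord(C(D))\leq62\sqrt c$.
\end{theorem}

As in \cite{Al,AD,Sar}, we compare torsion orders by factoring a power of $H$
through other complexes. The factorisation uses the idempotents of \cite{BM}, with
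their denominators cleared.

\begin{lemma}\label{lem:cut}
Let $\gamma$ be a simple closed curve meeting $D$ transversely in $2w$ points, away
from the crossings and the base point. There is a diagram $D'$, disjoint from
$\gamma$ and differing from $D$ only by crossingless arcs in a thin neighbourhood
of $\gamma$, such that
$$
\ord(C(D))\leq\ord(C(D'))+2w.
$$
\end{lemma}

\begin{proof}
Number the points in order along $\gamma$, and let $x_1,\ldots,x_{2w}$ be their
dots. For a crossingless matching $a$ of the points, let $D_a$ be the diagram
obtained by cutting $D$ along $\gamma$ and capping off both sides with $a$. There
are $w$ saddles from $D$ to $D_a$, and reversing them leads back to $D$. The
composite cobordism is the identity with a tube joining the sheets through $i$ and
$j$, for each pair $\{i,j\}$ of $a$. By the formula for $\Delta(1)$ it acts as
$$
T_a=\prod_{\{i,j\}\in a}(x_i+x_j-H).
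$$
So the chain map $T_a$ factors through $C(D_a)$.

For $I\subset\{1,\ldots,2w\}$ put
$\pi_I=\prod_{i\in I}x_i\prod_{i\notin I}(H-x_i)$, so that $\sum_I\pi_I=H^{2w}$.
Suppose that $\pi_I$ is non-zero on $C(D)$. Since $x(H-x)=0$, there is a complete
resolution in which no circle contains both a point of $I$ and a point outside
$I$. Its restriction to one side of $\gamma$ gives a matching $a$ that pairs
points of $I$ only with each other. The identities
$$
x_ix_j=x_i(x_i+x_j-H),\qquad(H-x_i)(H-x_j)=-(H-x_i)(x_i+x_j-H)
$$
show that $\pi_I$ is a multiple of $T_a$ by a polynomial in $H$ and the dots.

Thus $H^{2w}$ is a sum of chain maps, each factoring through some $C(D_a)$. Chain
maps send torsion classes to torsion classes, so we may take for $D'$ a diagram
$D_a$ of largest torsion order.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
We use induction on $c$, for the reduced and unreduced complexes together. If
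$c\leq1$, then $D$ is a diagram of an unlink and there is no torsion.

Let $c\geq2$. By the theorem of Lipton and Tarjan \cite{LT}, the vertices of a
planar graph with $c$ vertices can be partitioned into sets $A,B,Y$ such that
$|A|,|B|\leq2c/3$, $|Y|\leq2\sqrt{2c}$, and no edge joins $A$ to $B$. Apply this
to the $4$-valent graph underlying $D$. Choose a set $A'$ with
$A\subset A'\subset A\cup Y$ and $c/3\leq|A'|\leq2c/3$. Every edge leaving $A'$
has an end in $Y$. So the boundary of a regular neighbourhood of the subgraph
induced on $A'$ is a union of disjoint curves meeting $D$ in at most $8\sqrt{2c}$
points.

Apply Lemma \ref{lem:cut} to each of these curves in turn. We arrive at a disjoint
union of two diagrams, each with at most $2c/3$ crossings, and its complex is the
tensor product of theirs. By (\ref{eq:kunneth}) and induction,
\[
\ord(C(D))\leq8\sqrt{2c}+62\sqrt{2c/3}\leq62\sqrt c.\qedhere
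\]
\end{proof}

\begin{proof}[Proof of parts 1 and 2 of the Main Theorem]
By Proposition \ref{prop:barrier} and Lemma \ref{lem:freeze} there is a switch
diagram with barrier exactly $r$. Theorem \ref{thm:knot} and Lemma \ref{lem:bars}
give a knot $K_r$ such that $R/(H^r)$ is a summand of $\BN^0(K_r)$. There is no
homology in positive degrees, so $\BN^0(K_r;k)=\BN^0(K_r)\otimes k$ for every
field $k$. By Lemma \ref{lem:lee}, the Lee spectral sequence of $K_{2r}$ has
$d_r\neq0$.

Applied directly to the diagram of Proposition \ref{prop:barrier}, Theorem
\ref{thm:knot} gives a knot with $\ord_k(K)\geq m$ and with at most
$57\cdot200m^2\leq(107m)^2$ crossings. This is the lower bound in part 2, and the
upper bound is Theorem \ref{thm:upper}.
\end{proof}

We have not tried to optimise the constants. The knot $K_r$ also has a non-zero
$r$-th differential in the Bar-Natan--Turner spectral sequence. Part 1 can be
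strengthened by taking connected sums.

\begin{corollary}
Every finitely generated bigraded torsion $k[H]$-module supported in even quantum
degrees is a direct summand of $\BN^*(K;k)$ for some ribbon knot $K$.
\end{corollary}

\begin{proof}
The reduced complex takes connected sums to tensor products and mirror images to
duals. So the complex of the ribbon knot $J_a=K_a\#(-K_a)$ has as summands both
$P_a\otimes P_a^\vee$ and a copy of $k[H]$ in bidegree $(0,0)$.

If $r\leq a$, then $H^a$ is null-homotopic on $P_r$. Hence the complex of $J_r$
contains some shift of $P_r$, and $P_r\otimes P_a\otimes P_a^\vee$ is the sum of
four copies of $P_r$, shifted by $(0,0)$, $(0,0)$ and $\pm(1,2a)$. The vectors
$(1,2r)$ and $(1,2r+2)$ generate $\Z\times2\Z$. Every shift of $P_r$ in even
quantum degrees is therefore a summand for some connected sum of copies of $J_r$
and $J_{r+1}$. A connected sum of such knots contains all the chosen summands,
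each tensored with the copies of $k[H]$ from the other factors.
\end{proof}

\section{HOMFLY-PT homology}\label{sec:homfly}

For each $N\geq1$, Rasmussen \cite{Ras15} constructed a spectral sequence $E(N)$
from the reduced HOMFLY-PT homology $\overline H(K)$ to reduced $\mathfrak{sl}_N$
homology. Its first differential is the natural candidate for the differential
$d_N$ predicted by Dunfield, Gukov and Rasmussen \cite{DGR}. For that prediction
to hold with this choice, all later differentials must vanish. Together with
Proposition \ref{prop:barrier}, the next result shows that for $N=1$ they need
not, and gives part 3 of the Main Theorem. We extend scalars to $\C$.

\begin{theorem}\label{thm:homfly}
If $D(S)$ represents a knot $K$ and $\ell(S)\geq1$, then the $r$-th differential
of $E(1)$ for $K$ is non-zero for some $r\geq\ell(S)$.
\end{theorem}

The HOMFLY-PT complex requires a braid diagram, so we pass through
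$\mathfrak{sl}_N$ homology, which does not. Let $N\geq3$. Let $C_N(D)$ be the
equivariant Khovanov--Rozansky complex \cite{KR,Kra} over $\C[H]$ whose potential
$p$ satisfies
$$
p'(x)=x^N+Hx,\qquad\deg x=2,\qquad\deg H=2N-2.
$$
We use two standard facts.
\begin{enumerate}
\item[(a)] The complex is a tensor product of local complexes of matrix
factorizations, and is invariant up to homotopy under the oriented Reidemeister
moves of tangles \cite{Kra}. At a crossing the oriented smoothing lies in degree
$0$, and the resolution with a wide edge lies in degree $1$ or $-1$ according to
the sign. A circle contributes $\C[H][x]/(p')$, generated in quantum degree $1-N$.
\item[(b)] When $H=1$, the polynomial $p'$ has distinct roots. The complex then
splits according to the eigenvalues of the dots, which are roots of $p'$, and the
two eigenvalues entering a wide edge are distinct. The homology of a knot lies in
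degree $0$, and a dot acts on it with each root as a simple eigenvalue
\cite{Gor,Wu,LL}.
\end{enumerate}

\begin{proposition}\label{prop:slN}
If $D=D(S)$ is a knot diagram, then the mapping cone of a dot $x_P$ on $C_N(D)$ has
torsion order at least $\ell(S)$.
\end{proposition}

\begin{proof}
Let $T$ be the local complex of $\sigma_1\sigma_2\sigma_1$, oriented as in Section
\ref{sec:poset}. The first and third crossings are negative, so smoothing one of
them gives a subcomplex $T_1$ or $T_3$. These are the complexes of
$e_1\sigma_2\sigma_1$ and $\sigma_1\sigma_2e_1$, with equal quantum shifts. By the
second Reidemeister move they are equivalent to $e_1e_2$ and $e_2e_1$ in degree
$0$. By the first Reidemeister move $T_1\cap T_3$, the complex of
$e_1\sigma_2e_1$, is equivalent to $e_1$ in degree $0$.

Now $T_1+T_3$ is equivalent to the cone of $T_1\cap T_3\ra T_1\oplus T_3$, and
$T/(T_1+T_3)$ lies in degrees $-2$ and $-1$. So $T$ is equivalent to a complex that
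ends in degree $0$ with $e_1e_2\oplus e_2e_1$, and the inclusions of these two
summands correspond to those of $T_1$ and $T_3$.

Do this at every switch. The homology of $C_N(D)$ vanishes in positive degrees,
and its degree $0$ part $M$ is a quotient of
$\bigoplus_s(\C[H][x]/(p'))^{\otimes f(s)}$. The relations are homogeneous, and
each involves only two adjacent states. The generator $1_s$ has quantum degree
$(2N-2)E(s)$, up to a constant independent of $s$.

Put $H=1$. By (b), the summand of $C_N(D)$ on which all the dots vanish is a single
line, at the oriented resolution. Let $\pi$ be the projection onto this line. The
subcomplex belonging to a state $s$, in which $T_1$ or $T_3$ is chosen at each
switch, contains the line as a summand. So $\pi$ is non-zero on the homology of
this subcomplex. As $\pi$ kills dots we have $\pi(1_s)\neq0$, and we rescale so
that $\pi(1_s)=1$.

Modulo dots, a homogeneous relation has the form $uH^i1_s-u'H^j1_{s'}$, with
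$u,u'\in\C$ and $i+E(s)=j+E(s')$. Applying $\pi$ gives $u=u'$, so the relation
holds in $\Pi(S)\otimes\C$. We therefore have a surjection
$$
M/x_PM\longrightarrow\Pi(S)\otimes\C,\qquad1_s\longmapsto[s].
$$
Both modules have rank one over $\C[H]$, by (b) and Lemma \ref{lem:bars}. Hence
every preimage of a torsion element is torsion, and $M/x_PM$ has torsion of order
at least $\ell(S)$. This module is the top homology of the cone of $x_P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:homfly}]
Choose a braid diagram $B$ of $K$ with a base point, whose dot we call $x$. The
diagrams $B$ and $D(S)$ are related by Reidemeister moves on the sphere that avoid
the base point, so Proposition \ref{prop:slN} holds for $C_N(B)$ as well.

We recall the construction of \cite[\S\S3--5]{Ras15}. For any potential $p$, the
factorization of a resolution of $B$ has a bounded horizontal grading and
differential $d_++d_-$. The map $d_+$ and the cube differential $d_v$ do not depend
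on $p$, while $d_-$ is linear in $p$ and lowers the horizontal degree. For our
potential write $d_-=\partial_N+H\partial_1$, where $\partial_j$ raises the
HOMFLY-PT quantum degree by $2j$.

Let $\cA$ be the sum, over all resolutions, of the unreduced $d_+$-homologies, and
let $\overline{\cA}$ be its reduced version. Then $\cA$ is free over $\C[x]$. The
unreduced factorization has an extra tensor factor with maps $0$ and $p'(x)$, and
$p'(0)=0$, so $\cA/x\cA$ is two copies of $\overline{\cA}$ compatibly with all the
differentials. The homology of $(\overline{\cA},d_v)$ is the finite dimensional
space $\overline H(K)$, and $E(1)$ is the spectral sequence of the double complex
$(\overline{\cA},d_v,\partial_1)$. Finally, the homology of $(\cA,\partial_N)$ is
concentrated in a single horizontal degree.

By the graded Nakayama lemma the last statement also holds for
$(\cA[H],\partial_N+H\partial_1)$. So for each resolution this homology is the
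homology of $d_++d_-$, and the total complex $(\cA[H],d_v+\partial_N+H\partial_1)$
is quasi-isomorphic to $C_N(B)$ over $\C[H,x]$. Taking cones of $x$, we conclude
that
\begin{equation}\label{eq:total}
\bigl(\overline{\cA}[H],\ d_v+\partial_N+H\partial_1\bigr)
\end{equation}
has torsion order at least $\ell(S)$, for every $N\geq3$.

Choose a homogeneous deformation retraction of $(\overline{\cA},d_v)$ onto
$\overline H(K)$. By the homological perturbation lemma, (\ref{eq:total}) is
equivalent to $\overline H(K)[H]$ with a differential that is a finite sum of words
in $\partial_N$, $H\partial_1$ and the homotopy. A word containing $\partial_N$
raises the quantum degree on $\overline H(K)$ by at least $2N$, and so vanishes
when $N$ is large.

Thus $(\overline{\cA}[H],d_v+H\partial_1)$ also has torsion order at least
$\ell(S)$. As in Section \ref{sec:BN}, a summand $\C[H]/(H^r)$ of its homology
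corresponds to a non-zero $r$-th differential in $E(1)$.
\end{proof}

\end{document}
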